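\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage{esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[The singular set of one-phase almost minimizers]{The singular set of almost minimizers of the one-phase problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the singular set of an almost minimizer of the one-phase energy in $\R^n$, with exponent $\beta\in(0,2)$, is covered by countably many $C^{1,\beta/2}$ manifolds of dimension $n-7$, up to a set of zero $\mathcal H^{n-7}$ measure. The exponent $\beta/2$ is optimal for the additive notion of almost minimality. We also prove that blow-ups are unique outside a set of dimension at most $n-8$. Nothing is assumed about the singular cones.
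\end{abstract}

\maketitle

\section{Introduction}

We study the singular points of the free boundary $F(u):=\p\{u>0\}\cap\Omega$, when $u\ge0$ is an almost minimizer of the one-phase energy
$$J(u,\Omega):=\int_\Omega(|\nabla u|^2+\chi_{\{u>0\}})\,dX,\qquad\Omega\subset\R^n.$$

For minimizers, Alt and Caffarelli \cite{AC} showed that $F(u)$ is smooth away from a closed singular set $\Sigma(u)$ of zero $\mathcal H^{n-1}$ measure. Weiss \cite{W} bounded the dimension of $\Sigma(u)$ by $n-d$, where $d$ is the lowest dimension in which a non-flat minimizing cone exists. One has $5\le d\le7$ by \cite{CJK,JS,DJ}, and $d=7$ by the recent preprint \cite{O}; see the survey \cite{FR}. We state our results with $d=7$, but the proofs do not depend on this value.

Almost minimizers were introduced by David and Toro \cite{DaT}, and their free boundaries were analyzed by David, Engelstein and Toro \cite{DaET} and by De Silva and Savin \cite{DS}. According to \cite[Theorem 1.2]{DS}, $F(u)$ is a $C^{1,\alpha}$ hypersurface outside a closed set $\Sigma(u)$ of dimension at most $n-5$, a bound that becomes $n-7$ with \cite{O}. The finest description of $\Sigma(u)$ that we know of is due to Edelen and Engelstein \cite{EE}: it has locally finite $\mathcal H^{n-7}$ measure, and almost all of it lies on countably many $C^1$ manifolds. Uniqueness of the blow-up is known when one blow-up has an isolated singularity, for minimizers \cite{ESV} and for stationary solutions \cite{CV}.

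Our first theorem carries the partial regularity theorem of \cite{DS} over to the singular set itself, with the best exponent. The definition of almost minimizer is given in Section 2, and it includes the one in \cite{DS}.

\begin{thm}\label{main}
Let $u$ be an almost minimizer for $J$ in $B_1\subset\R^n$, $n\ge8$, with exponent $\beta\in(0,2)$. There are countably many $(n-7)$-dimensional manifolds $M_i$ of class $C^{1,\beta/2}$ such that
$$\mathcal H^{n-7}\Big(\Sigma(u)\setminus\bigcup_iM_i\Big)=0.$$
Moreover, at $\mathcal H^{n-7}$-almost every $z\in\Sigma(u)$ there is an $(n-7)$-dimensional subspace $V_z$ for which
\begin{equation}\label{decay}
\fint_{B_r(z)}|\nabla_{V_z}u|^2\le C(z)\,r^\beta\qquad\text{for all small }r.
\end{equation}
\end{thm}

Here $\nabla_Vu$ is the projection of $\nabla u$ on $V$. For minimizers the theorem gives $C^{1,\alpha}$ manifolds for every $\alpha<1$. It has the following converse.

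\begin{thm}\label{sharp}
Let $n\ge8$, $\beta\in(0,2)$, and let $M\ni0$ be an $(n-7)$-dimensional manifold of class $C^{1,\beta/2}$ in $\R^n$. In some ball $B_r$ there is an almost minimizer with exponent $\beta$, in the sense of Definition \ref{def}, such that $\Sigma(u)=M\cap B_r$. In particular $\beta/2$ cannot be replaced by a larger number in Theorem \ref{main}.
\end{thm}

The starting point for Theorem \ref{main} is the next result, whose exceptional set is smaller by a full dimension.

\begin{thm}\label{unique}
Let $u$ be as in Theorem \ref{main}. There is a set $\Sigma'$ of Hausdorff dimension at most $n-8$ such that at each $z\in\Sigma(u)\setminus\Sigma'$ the blow-up $U_z$ is unique, it is invariant along an $(n-7)$-dimensional subspace, and for small $r$
\begin{equation}\label{rate}
\|r^{-1}u(z+r\,\cdot)-U_z\|_{L^2(B_1)}\le C(z)\,|\log r|^{-\eta},\qquad\eta=\eta(n)>0.
\end{equation}
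The set $\Sigma(u)\setminus\Sigma'$ is contained in countably many $C^1$ manifolds of dimension $n-7$.
\end{thm}

We do not know whether the blow-up is unique at every point, or whether the null set in Theorem \ref{main} can be taken of dimension $n-8$.

The proof of Theorem \ref{unique} uses Simon's idea of applying a \L ojasiewicz inequality on the cross sections of a cylinder \cite{S1,S3}, together with covering arguments in the style of \cite{CN,NV}. Theorem \ref{main} presents two further difficulties, because the minimizing cones in $\R^7$ are not classified. First, a cone need not be integrable, so we cannot count on a power rate in \eqref{rate}. We therefore follow only the derivatives of $u$ along the singular set. Second, these derivatives might concentrate near the singular set. Simon's non-concentration estimates \cite{S2} are in terms of the distance to a cone, which may be far too large for our purpose. Instead we compare $u$ with the quantiles of a random family of deformations of $u$, and we use an identity of Pohozaev type. As in Menne's work on varifolds \cite{M}, the decay is obtained by working at density points.

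Section 2 collects the basic properties of almost minimizers, and Theorem \ref{unique} is proved in Section 3. Section 4 contains the non-concentration estimate. In Section 5 we prove Theorems \ref{main} and \ref{sharp}.

\section{Basic properties of almost minimizers}

\begin{defn}\label{def}
A function $0\le u\in H^1(B)$ is a \emph{$\sigma$-minimizer} in the ball $B$ if $J(u,B)\le J(v,B)+\sigma$ whenever $v-u\in H^1_0(B)$. It is an \emph{almost minimizer} in $\Omega$, with constant $\kappa>0$ and exponent $\beta$, if it is a $\kappa r^{n+\beta}$-minimizer in every ball $B_r(X)\Subset\Omega$.
\end{defn}

This is the additive notion of \cite{DEST}, where such functions are shown to be locally Lipschitz. In \cite{DaT,DS} one requires instead $J(u,B_r)\le(1+\kappa r^\beta)J(v,B_r)$. By the Lipschitz estimate of those papers, this implies Definition \ref{def} locally, with the same $\beta$. Our results are local, so we assume that $u$ is Lipschitz in $B_1$ and consider only points of $\overline B_{1/2}$.

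We set $m:=n-d\ge1$ and write $X=(x,y)\in\R^d\times\R^m$,
$$u_{z,r}(X):=u(z+rX)/r,\qquad R_zu:=(X-z)\cdot\nabla u-u.$$
The rescaling $u_{z,r}$ is an almost minimizer with constant $\kappa r^\beta$.

\subsection{Known results} We use the following facts, for which we also refer to \cite{V}.

\smallskip
(A) \emph{Compactness} \cite{DaT}. A bounded, uniformly Lipschitz sequence of $\sigma_j$-minimizers with $\sigma_j\to0$ has a subsequence converging to a minimizer, locally uniformly and in $H^1_{loc}$.

\smallskip
(B) \emph{Monotonicity} \cite{W,DaET}. Let $W(u,z,r):=r^{-n}J(u,B_r(z))-r^{-n-1}\int_{\p B_r(z)}u^2$. If $u$ is a $\sigma(t)$-minimizer in $B_t(z)$ for $s<t<r$, then comparison with homogeneous extensions gives
\begin{equation}\label{weiss}
W(u,z,r)-W(u,z,s)\ge\int_{B_r(z)\setminus B_s(z)}\frac{|R_zu|^2}{|X-z|^{n+2}}-n\int_s^r\frac{\sigma(t)}{t^{n+1}}\,dt.
\end{equation}
For an almost minimizer and $z\in F(u)$, the limit $\Theta(z):=W(u,z,0+)$ exists and all blow-ups are \emph{minimizing cones}, that is, nonzero global minimizers homogeneous of degree one. The closed set $\Sigma(u)$ consists of the points where no blow-up is flat.

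\smallskip
(C) \emph{Cones} \cite{W,CJK}. The \emph{spine} of a cone is its space of translation invariance. The spine of a non-flat minimizing cone in $\R^n$ has dimension at most $m$. A function $U(x,y)=b(x)$ is a minimizing cone exactly when $b$ belongs to the family $\mathcal K$ of minimizing cones in $\R^d$. This family is compact. Each $b\in\mathcal K$ has smooth free boundary away from $0$, and with $\nu=\nabla b$ it satisfies
\begin{equation}\label{stable}
\int_{\{b>0\}}|\nabla\phi|^2+\int_{F(b)}b_{\nu\nu}\phi^2\ge0,\qquad\phi\in C_c^\infty(\R^d\setminus\{0\}).
\end{equation}

(D) \emph{Convergence at regular points.} Let $u_j$ be uniformly Lipschitz almost minimizers with constants $\kappa_j\to0$, converging in an open set $G$ to a minimizer $U$ without singular points. On each $G'\Subset G$ we can write, for large $j$, $u_j=\bar u_j^+$ and $U=\bar U^+$, where $\bar u_j\to\bar U$ in $C^1$ and $|\nabla\bar U|=1$ on $\{\bar U=0\}$. This follows from non-degeneracy, the improvement of flatness and the interior $C^{1,\beta/2}$ estimate of \cite{DS}, whose proofs use only the additive inequality once $u$ is Lipschitz. If the $u_j$ are minimizers, then $\bar u_j\to\bar U$ in $C^\infty$ by \cite{AC,KN}, and we say that $u_j\to U$ \emph{smoothly}.

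\subsection{A Pohozaev estimate}
Let $\Phi(X)=X+\phi(X)a$, where $\phi\in C_c^\infty$, $a\in\R^n$ and $|a||\nabla\phi|\le1/2$. The function $\tilde u=u\circ\Phi^{-1}$ satisfies
\begin{equation}\label{grad}
\nabla\tilde u\circ\Phi=\nabla u-\frac{(a\cdot\nabla u)\nabla\phi}{1+a\cdot\nabla\phi},
\end{equation}
and $\det D\Phi=1+a\cdot\nabla\phi$. This gives the exact formula
\begin{equation}\label{var}
J(\tilde u)=J(u)+\delta J_u[\phi a]+\int\frac{(a\cdot\nabla u)^2|\nabla\phi|^2}{1+a\cdot\nabla\phi},
\end{equation}
where $\delta J_u[\xi]:=\int(|\nabla u|^2+\chi_{\{u>0\}})\dv\xi-2\nabla u\cdot D\xi\nabla u$.

\begin{lem}\label{poh}
Let $u$ be a $\sigma$-minimizer and $v$ a $\sigma'$-minimizer in $B_{10}$, with $u=v$ outside $B_8$. For every unit vector $e$ and $0<s\le c(n)$,
$$\Big|\int_{B_8}(u_e^2-v_e^2)\Big|\le C(n)\Big(s\int_{B_{10}}(u_e^2+v_e^2)+\frac{\sigma+\sigma'}s\Big).$$
\end{lem}

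\begin{proof}
Take $\phi\in C_c^\infty(B_{10})$ equal to $X\cdot e$ in $B_8$. Formula \eqref{var} with $a=\pm se$ gives $|\delta J_u[\phi e]|\le\sigma/s+Cs\int u_e^2$, and similarly for $v$. On the other hand
$$\delta J_u[\phi e]-\delta J_v[\phi e]=J(u,B_8)-J(v,B_8)-2\int_{B_8}(u_e^2-v_e^2),$$
and the two energies differ by at most $\sigma+\sigma'$.
\end{proof}

\section{Uniqueness of blow-ups}

\subsection{A \L ojasiewicz inequality near cylinders}
For a $\sigma$-minimizer $u$ in $B_{10n}$, with $\sigma\le1$, we write $W(u,r)=W(u,0,r)$ and
$$\mathcal E(u):=\sqrt\sigma+\int_{B_{10n}}(|R_0u|^2+|\nabla_yu|^2).$$

\begin{prop}\label{loj}
There are a finite set $\mathcal D\subset\R$ and $p\in(1/2,1)$, depending only on $n$, such that if $u$ is as above, $u(0)=0$ and $|\nabla u|\le L$, then
$$\dist(W(u,1),\mathcal D)\le C(n,L)\,\mathcal E(u)^p.$$
\end{prop}

We need two lemmas. The first lets us compute $W$ away from the axis $\{x=0\}$. By a \emph{weight} we mean a smooth function $g(|x|^2,y)$ with compact support in $\{|x|<5,\ \max|y_i|<5\}$. We denote by $g'$ its derivative in the first variable, and set
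$$\mathcal W_u(g):=\int g\,(|\nabla u|^2+\chi_{\{u>0\}})+2g'u^2.$$

\begin{lem}\label{const}
If $g$ is a weight with $\int_{\R^n}g=0$, then $|\mathcal W_u(g)|\le C\mathcal E(u)$, where $C$ depends on $g$ and on a bound for $\|u\|_{H^1}$.
\end{lem}

\begin{proof}
Write $A\approx B$ for $|A-B|\le C\mathcal E(u)$. By \eqref{var} with $|a|\sim\sqrt\sigma$, we have $\delta J_u[\xi]\approx0$ for each test field $\xi$. Comparison with $(1\pm c\sqrt\sigma\phi)u$ gives $\int\nabla u\cdot\nabla(\phi u)\approx0$. Put $S:=x\cdot\nabla_xu-u=R_0u-y\cdot\nabla_yu$. Then $\int S^2\approx0$, and for a weight $\phi$
$$\nabla\phi\cdot\nabla u=2\phi'(u+S)+\nabla_y\phi\cdot\nabla_yu.$$
If $g=\p_{y_i}\phi$, the field $\xi=\phi\,e_{y_i}$ gives
$$\int g\,(|\nabla u|^2+\chi_{\{u>0\}})\approx2\int u_{y_i}\nabla\phi\cdot\nabla u\approx4\int\phi'uu_{y_i}=-2\int g'u^2.$$
If $g=\dv_x(\phi x)=d\phi+2|x|^2\phi'$, the field $\xi=(\phi x,0)$ gives
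\begin{align*}
\int g\,(|\nabla u|^2+\chi_{\{u>0\}})&\approx2\int\phi|\nabla u|^2+(u+S)\nabla\phi\cdot\nabla u\approx2\int S\,\nabla\phi\cdot\nabla u\\
&\approx4\int\phi'Su=-2\int\big((d+2)\phi'+2|x|^2\phi''\big)u^2=-2\int g'u^2.
\end{align*}

Every weight of zero mean is a sum of weights of these two kinds. Indeed, let $g_0=\int g\,dy$ and fix $\psi(y)$ of integral one, supported near $0$. Then $g-g_0\psi$ has zero mean in $y$, so it is of the form $\sum\p_{y_i}\phi_i$. Moreover $g_0=\dv_x(\phi_0x)$ with $\phi_0(t)=\int_0^1g_0(s^2t)s^{d-1}ds$, and $\phi_0\psi$ is a weight because $\int_{\R^d}g_0=0$.
\end{proof}

The second lemma is a \L ojasiewicz--Simon inequality for
$$\mathcal F(c):=\int_{S^{d-1}}|\nabla c|^2-(d-1)c^2+\chi_{\{c>0\}}.$$
Versions of it appear in \cite{ESV,CV}. We prove the form we need by the method of \cite{S1}. Let $b\in\mathcal K$, restricted to the sphere, and let $\Omega_b=\{b>0\}\subset S^{d-1}$. For small $\psi\in\mathcal X:=C^{2,1/2}(\overline{\Omega_b})$, define $c_\psi$ by
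\begin{equation}\label{chart}
c_\psi\circ T_\psi=(1+b\psi)b,\qquad T_\psi(\theta):=\frac{\theta-\psi\nabla b}{|\theta-\psi\nabla b|},
\end{equation}
and $c_\psi=0$ outside $T_\psi(\Omega_b)$. Here derivatives are taken on the sphere. Let
$$\mathcal R(\psi):=\big((\Delta c_\psi+(d-1)c_\psi)\circ T_\psi,\ (|\nabla c_\psi|^2-1)\circ T_\psi\big)\in\mathcal Y,$$
where $\mathcal Y:=C^{0,1/2}(\overline{\Omega_b})\times C^{1,1/2}(\p\Omega_b)$.

\begin{lem}\label{ls}
There are $\eps_b,C>0$ and $\vartheta_b\in(0,1]$ such that
$$|\mathcal F(c_\psi)-\mathcal F(b)|\le C\|\mathcal R(\psi)\|_{\mathcal Y}^{1+\vartheta_b}\qquad\text{if }\|\psi\|_{\mathcal X}<\eps_b.$$
If $c_j\to c$ smoothly and $c\in\mathcal N_b:=\{c_\psi:\|\psi\|_{\mathcal X}<\eps_b\}$, then $c_j\in\mathcal N_b$ for large $j$.
\end{lem}

\begin{proof}
The function $a:=b^2+|\nabla b|^2$ is positive on $\overline{\Omega_b}$, and $a\psi$ is the linearization of $c_\psi$ at $0$. The last statement follows by solving \eqref{chart} for $\psi(\theta)$, with $\bar c_j$ in place of $c_\psi$, by the implicit function theorem.

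The maps $f(\psi):=\mathcal F(c_\psi)$ and $\mathcal R$ are analytic near $0$, as one sees by pulling back the metric by $T_\psi$. Under a variation $\dot c$ in which the boundary has outer normal speed $v$, the first variation of $\mathcal F$ is
$$-2\int_{\{c>0\}}(\Delta c+(d-1)c)\,\dot c+\int_{\p\{c>0\}}(1-|\nabla c|^2)\,v.$$
Hence $\|Df(\psi)\|\le C\|\mathcal R(\psi)\|$. Also $\mathcal R(0)=0$, and
$$D\mathcal R(0)\psi=\big((\Delta+d-1)(a\psi),\ 2(\p_\nu-b_{\nu\nu})(a\psi)\big)$$
is a Robin problem, hence Fredholm of index zero. Let $\Pi$ be a projection onto its kernel, and let $\iota$ be an isomorphism of the kernel onto a complement of the range. Then $\mathcal R+\iota\Pi$ has a local analytic inverse $\Psi$.

The point $\psi'=\Psi(\iota\Pi\psi)$ satisfies $\|\psi-\psi'\|\le C\|\mathcal R(\psi)\|$. Thus $\|Df\|\le C\|\mathcal R(\psi)\|$ on the segment from $\psi$ to $\psi'$, and $|f(\psi)-f(\psi')|\le C\|\mathcal R(\psi)\|^2$. The classical \L ojasiewicz inequality for $f\circ\Psi\circ\iota$ on the kernel gives $|f(\psi')-f(0)|\le C\|Df(\psi')\|^{1+\vartheta_b}$, and the lemma follows.
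\end{proof}

\begin{proof}[Proof of Proposition \ref{loj}]
By (C) and (D), finitely many sets $\mathcal N_{b_i}$ cover $\mathcal K$. Let $\mathcal D$ consist of $0$ and the numbers $|B_1|\mathcal F(b_i)/|S^{d-1}|$, and fix $p$ with $1<2p<1+\min\vartheta_{b_i}$.

If the inequality fails, there is a sequence with $\dist(W(u_j,1),\mathcal D)>j\,\mathcal E(u_j)^p$. Then $\mathcal E(u_j)\to0$, and a subsequence converges to $U=b(x)$, with $b\in\mathcal K$ or $b=0$. We drop the index $j$ and write $\mathcal E=\mathcal E(u)$.

\emph{Step 1: replacement.} For a radial weight $g(|X|^2)$ we have
$$\mathcal W_u(g)=\int_0^\infty-2g'(r^2)r^{n+1}W(u,r)\,dr,\qquad\int_{\R^n}g=|B_1|\int_0^\infty-2g'(r^2)r^{n+1}dr.$$
By Lemma \ref{const}, any two fixed smooth averages of $W(u,\cdot)$ over subintervals of $(1/2,5)$ differ by $O(\mathcal E)$. With \eqref{weiss} this gives $W(u,4)-W(u,2)\le C\mathcal E$.

Let $G:=\{2<|x|<3,\ |y|<1\}$, and let $v\ge0$ minimize $J$ among the functions equal to $u$ outside $G$. Then $v$ is also a $\sigma$-minimizer in $B_{10n}$. Lemma \ref{poh} with a small fixed $s$ gives $\int|\nabla_yv|^2\le C\mathcal E$. Since $W(v,4)\le W(u,4)$ and $W(v,r)=W(u,r)$ for $r\le2$, \eqref{weiss} gives $\int_G|R_0v|^2\le C\mathcal E$. Thus $\mathcal E(v)\le C\mathcal E$.

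Fix a weight $g_0$ of integral one supported in $G$. We apply Lemma \ref{const} to $v$, to compare $g_0$ with radial weights that average $W$ over $(1/2,1)$ and over $(1,2)$. Using \eqref{weiss} again, we find
\begin{equation}\label{Wg}
W(u,1)=|B_1|\,\mathcal W_v(g_0)+O(\mathcal E).
\end{equation}

\emph{Step 2: cross sections.} By the Poincar\'e inequality in $y$, $\|v-u\|_{L^2}^2\le C\mathcal E$. Hence the minimizers $v$ converge to $U$ smoothly inside $G$. If $b=0$, then $v$ vanishes on the support of $g_0$, and \eqref{Wg} gives a contradiction.

Otherwise $b\in\mathcal N_{b_i}$ for some $i$. Write $v(r\theta,y)=r\,c(r,y,\theta)$. Eventually $c(r,y,\cdot)\in\mathcal N_{b_i}$ on the support of $g_0$. Since $2g_0'=x\cdot\nabla_xg_0/|x|^2$, an integration by parts gives
\begin{equation}\label{slice}
\mathcal W_v(g_0)=\int g_0\big(|\nabla_\theta c|^2-(d-1)c^2+\chi_{\{c>0\}}+r^2|\nabla_{r,y}c|^2\big)\,dX.
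\end{equation}
The equations $\Delta v=0$ in $\{v>0\}$ and $|\nabla v|=1$ on $F(v)$ read
$$\Delta_\theta c+(d-1)c=-r^2\Delta_{r,y}c-(d+1)r\,c_r,\qquad|\nabla_\theta c|^2-1=-r^2|\nabla_{r,y}c|^2.$$
Inside $G$, on the uniformly smooth domains $\{v>0\}$, the function $\nabla_{r,y}c$ is bounded in every $C^k$ and is $O(\mathcal E^{1/2})$ in $L^2$. By interpolation it is $O(\mathcal E^{1/2-\eps})$ in $C^2$, for every $\eps>0$. Lemma \ref{ls} now gives $|\mathcal F(c(r,y,\cdot))-\mathcal F(b_i)|\le C\mathcal E^p$. By \eqref{Wg} and \eqref{slice}, $\dist(W(u,1),\mathcal D)\le C\mathcal E^p$, a contradiction.
\end{proof}

\subsection{The exceptional set}
We prove Theorem \ref{unique} in a slightly more precise form. A compact set $E\subset\Sigma(u)$ is called \emph{admissible} if it lies on an $m$-dimensional $C^1$ manifold $M$, if $u_{z,r}\to U_z$ as $r\to0$ uniformly for $z\in E$, and if the spine $V_z$ of $U_z$ equals $T_zM$. In that case $z\mapsto U_z$ is continuous on $E$. We show that $\Sigma(u)\setminus\Sigma'$ is a countable union of admissible sets.

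\begin{proof}[Proof of Theorem \ref{unique}]
Fix a large integer $s$, and set $r_k=2^{-sk}$ and
$$D_k(z):=r_k^{\beta/2}+r_k^{-n-2}\int_{B_{r_k}(z)}|R_zu|^2.$$
For $k\ge2$, we say that $z\in\Sigma(u)$ is \emph{fast at step $k$} if
$$\dist(W(u,z,r_k),\mathcal D)\le A\,D_{k-1}(z)^p,$$
and \emph{slow} otherwise. The constant $A$ depends on $s$ and $u$.

\emph{Step 1: slow points.} If $A$ is large, the points of a ball of radius $r_k$ that are slow at step $k$ lie within $r_{k+1}$ of an affine $(m-1)$-plane. Otherwise we find slow points $z_0,\dots,z_m$ in the ball, each at distance at least $r_{k+1}$ from the affine span of the previous ones. Let $V$ be the span of the vectors $z_i-z_0$, and let $z$ be the point among them with the largest $D_{k-1}$. Since $(z_i-z_0)\cdot\nabla u=R_{z_0}u-R_{z_i}u$, we have $\mathcal E(u_{z,r_k})\le C(s)D_{k-1}(z)$ in coordinates where $V$ is the $y$-space. By Proposition \ref{loj}, $z$ is fast, a contradiction.

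Thus a ball of radius $r_k$ is covered by $C(n)2^{sn}$ balls of radius $r_{k+1}$, and its slow points by $C(n)2^{s(m-1)}$ such balls. Let $Z_k$ be the set of points that are fast at no more than $k/s$ of the steps $2,\dots,k$. There are at most $2^k$ choices for these steps, so $Z_k$ is covered by $C(s)C_1(n)^kr_k^{-(m-1)}$ balls of radius $r_k$. Hence $Z^{(s)}:=\limsup_kZ_k$ has dimension at most $m-1+C(n)/s$, and $\bigcap_sZ^{(s)}$ has dimension at most $m-1$.

\emph{Step 2: convergence.} Let $z\notin Z^{(s)}$ and $a_k:=\sum_{i\ge k}D_i(z)$. By \eqref{weiss},
$$a_k\le C\big(|W(u,z,r_k)-\Theta(z)|+r_k^{\beta/2}\big).$$
There are infinitely many fast steps, so $\Theta(z)\in\mathcal D$. At every large fast step we obtain $a_k\le C(a_{k-1}-a_k)^p$. With $\lambda:=1/p-1\in(0,1)$, this implies $a_k^{-\lambda}-a_{k-1}^{-\lambda}\ge c>0$, as one checks separately for $a_{k-1}\le2a_k$ and for $a_{k-1}>2a_k$. For all large $k$ there are more than $k/s$ fast steps up to $k$. Therefore $a_k\le Ck^{-1-2\eta}$, where $1+2\eta=1/\lambda$. By the Cauchy--Schwarz inequality,
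$$\sum_{i\ge k}D_i^{1/2}\le\sum_{l\ge0}(2^lk\,a_{2^lk})^{1/2}\le Ck^{-\eta}.$$
Since $\|r\p_ru_{z,r}\|^2_{L^2(B_1)}\le CD_k$ for $r_{k+1}\le r\le r_k$, we obtain \eqref{rate}.

\emph{Step 3: covering.} For $l\in\mathbb N$, let $E_l$ be the set of $z\in\Sigma(u)$ at which \eqref{rate} holds with $C(z)=l$ for $r\le1/l$. It is compact, and $U_z$ is continuous on it. Suppose that $z_i\ne z_i'$ in $E_l$ tend to $z$, and that $(z_i'-z_i)/|z_i'-z_i|\to e$. The rescalings of $u$ by $|z_i'-z_i|$ about $z_i$ and about $z_i'$ both tend to $U_z$. Hence $U_z(\cdot+e)=U_z$, and $e\in V_z$.

It follows that near $z$ the set $E_l$ lies on a Lipschitz graph over $V_z$. So the points of $E_l$ with $\dim V_z<m$ form a set of dimension at most $m-1$. The remaining points form a compact set on which $V_z$ is continuous, and Whitney's $C^1$ extension theorem shows that it is a finite union of admissible sets. We let $\Sigma'$ be the complement in $\Sigma(u)$ of all these admissible sets.
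\end{proof}

\section{Non-concentration}

In this section we fix an admissible set $E$ and a point $z\in E$, and we choose coordinates in which $U_z=U=b(x)$. Then $a\cdot\nabla b\not\equiv0$ for $a\in\R^d\setminus\{0\}$. Also $|\nabla b|\ge c>0$ in $\{b>0\}$, because $x\cdot\nabla b=b$ and $|\nabla b|=1$ on $F(b)\setminus\{0\}$. Constants may depend on $u$, $E$ and $z$, but not on the sequences considered.

\subsection{Approximation by Jacobi fields}
A \emph{Jacobi field} in an open set $G\subset\{x\ne0\}$ is a smooth function $w$ on $\overline{\{U>0\}}\cap G$, extended by zero, with
$$\Delta w=0\quad\text{in }\{U>0\},\qquad w_\nu=U_{\nu\nu}w\quad\text{on }F(U).$$

\begin{lem}\label{lin}
Let $v_j,v_j'$ be uniformly Lipschitz almost minimizers in $G$ with constants $\kappa_j\to0$, both converging to $U$. For $G'\Subset G$ and large $j$,
\begin{equation}\label{sup}
\sup_{G'}|v_j-v_j'|\le C\big(\|v_j-v_j'\|_{L^2(G)}+\sqrt{\kappa_j}\big).
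\end{equation}
Let $\kappa_j=o(\delta_j^2)$, and let $w_j$ be either $(v_j-v_j')/\delta_j$ or $\p_{y_i}v_j/\delta_j$. If $w_j$ is bounded in $L^2(G)$, then a subsequence converges strongly in $L^2_{loc}(G)$ to a Jacobi field.
\end{lem}

\begin{proof}
We work near a point of $F(U)$, and write $X=(X',X_n)$ with $X_n$ in the direction of the normal, so that $y$ is part of $X'$. By (D), the hodograph transforms $\psi_j$, defined by $\bar v_j(X',\psi_j(X',t))=t$ for $t\ge0$, converge in $C^1$ to the transform $\psi$ of $U$. The same holds for $\psi_j'$. The energy becomes $\int\mathcal L(\nabla\psi_j)$, where $\mathcal L(p)=(1+|p'|^2)/p_n+p_n$ is uniformly convex near $e_n$.

Let $\phi$ be Lipschitz and supported in a ball of radius $s$, with no condition on $\{t=0\}$. If $\lambda\|\nabla\phi\|_\infty\le c$, then $\psi_j\pm\lambda\phi$ and $\psi_j'\pm\lambda\phi$ are transforms of competitors. By Taylor's formula, $g_j:=\psi_j-\psi_j'$ satisfies
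\begin{equation}\label{weak}
\Big|\int_{\{t>0\}}A_j\nabla g_j\cdot\nabla\phi\Big|\le C\lambda\int_{\{t>0\}}|\nabla\phi|^2+\frac{C\kappa_js^n}\lambda,
\end{equation}
where $A_j\to D^2\mathcal L(\nabla\psi)$ uniformly. Let $B_s^+$ denote the part in $\{t>0\}$ of a ball centered in $\{t\ge0\}$, let $\bar g_j$ be the mean of $g_j$ on it, and put $\omega_j(s):=s^{-2}\fint_{B_s^+}|g_j-\bar g_j|^2$. Testing with $g_j-\bar g_j$ times the square of a cutoff, and a small fixed $\lambda$, we get
\begin{equation}\label{cacc}
\fint_{B_{s/2}^+}|\nabla g_j|^2\le C(\omega_j(s)+\kappa_j).
\end{equation}
The choice $\lambda=\sqrt{\kappa_j}/\|\nabla\phi\|_\infty$ bounds the left side of \eqref{weak} by $C\sqrt{\kappa_j}\,s^n\|\nabla\phi\|_\infty$.

Consequently, along any sequence of balls with $\kappa_j=o(\omega_j(s_j))$, the rescaled and normalized functions $g_j-\bar g_j$ subconverge in $L^2$, on the ball of half the radius, to a solution of a linear conormal problem with smooth coefficients. Such solutions obey a uniform Lipschitz estimate. Arguing by contradiction, we find $\theta$ and $C$ such that $\omega_j(\theta s)\le\theta^{-1}\omega_j(s)+C\kappa_j$ for all balls and large $j$. By Campanato's criterion, the local $C^{0,1/2}$ norm of $g_j$ is at most $C(\|g_j\|_{L^2}+\sqrt{\kappa_j})$.

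Since $v_j,v_j'$ increase at a definite rate in $X_n$ where they are positive, the $L^2$ and $L^\infty$ norms of $g_j$ and of $v_j-v_j'$ control each other locally. This gives \eqref{sup}. If $g_j/\delta_j\to g$, then $(v_j-v_j')/\delta_j\to w:=-U_n\tilde g$ boundedly and almost everywhere, where $\tilde g(X)=g(X',U(X))$. In the original variables the conormal problem for $g$ is $\dv(U_n^2\nabla\tilde g)=0$, $\tilde g_\nu=0$. This says that $w$ is a Jacobi field.

Finally let $e=e_{y_i}$ and $H_j:=\p_e\psi_j/\delta_j$. Applying \eqref{cacc} with $v_j'=v_j(\cdot+\tau e)$, we get locally $\|H_j(\cdot+\tau e)-H_j\|_{L^2}\le C\tau+o(1)$, uniformly for small $\tau>0$. So $H_j$ is within $C\tau+o(1)$ of its average $(\psi_j(\cdot+\tau e)-\psi_j)/(\tau\delta_j)$, which subconverges to a solution of the conormal problem. Letting $\tau\to0$, we see that the same is true of $H_j$. It remains to note that $\p_ev_j=-\p_e\psi_j/\p_t\psi_j$ at corresponding points.

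Near a point where $U>0$ the same proof applies with $\psi_j=v_j$ and $\mathcal L(p)=|p|^2$. Near an interior point of $\{U=0\}$ all the functions vanish for large $j$.
\end{proof}

We can expand a Jacobi field that is independent of $y$ in the Robin eigenfunctions of $\Omega_b$. The coefficients solve $r^2f''+(d-1)rf'=\lambda_if$, with $\lambda_i\to\infty$. Let $\Gamma$ be the discrete set of real parts of the roots of $\gamma(\gamma+d-2)=\lambda_i$. Then
\begin{equation}\label{liou}
\text{if $\gamma\notin\Gamma$, a Jacobi field $w(x)$ with $|w|\le|x|^\gamma$ in $\R^d\setminus\{0\}$ is zero.}
\end{equation}

\subsection{Comparison of slices}
Let $r_j\to0$, and let $V_j\to V_z$ be $m$-dimensional subspaces. Choose rotations $O_j\to I$ with $O_jV_z=V_j$, and set
$$u_j(X):=u_{z,r_j/20}(O_jX),\qquad T_j:=\int_{B_{20}}|\nabla_yu_j|^2,\qquad\kappa_j:=\kappa r_j^\beta.$$
Then $u_j\to U$ and $T_j\to0$. The part of the rescaled set $E$ in $\{|x|<1,\ |y|<4\}$ is a graph $\{(\zeta_j(y),y):y\in Y_j\}$, with $\zeta_j\to0$ uniformly. By admissibility,
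\begin{equation}\label{neck}
(u_j)_{(\zeta_j(y),y),\rho}\to U\qquad\text{uniformly for }y\in Y_j,\ 0<\rho\le1.
\end{equation}
Given $\gamma<1$, we define for $y\in Y_j$
$$\mathcal M_j(y)^2:=T_j+\kappa_j+\sup_{0<\rho\le1}\rho^{2-2\gamma-n}\int_{B_\rho(\zeta_j(y),y)}|\nabla_yu_j|^2.$$
The next lemma compares the slices of $u_j$ through two points of $E$. It gains one power of the distance to the axis over the bound for $\nabla_yu_j$.

\begin{lem}\label{slices}
Let $\gamma<1$, $\gamma\notin\Gamma$. The following holds for large $j$ and all $y,y'\in Y_j$, with $\zeta=\zeta_j(y)$, $\zeta'=\zeta_j(y')$, $\mathcal M=\mathcal M_j(y)+\mathcal M_j(y')$ and $0<|x|\le1$.

\emph{(a)} If $\gamma<0$, then $|u_j(\zeta+x,y)-u_j(\zeta+x,y')|\le C\mathcal M|x|^\gamma$ and $|\zeta-\zeta'|^{1-\gamma}\le C\mathcal M$.

\emph{(b)} If $\gamma>0$, then $|u_j(\zeta+x,y)-u_j(\zeta'+x,y')|\le C\mathcal M|x|^\gamma$ and $|\zeta-\zeta'|\le C\mathcal M$.
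\end{lem}

\begin{proof}
The points $y,y'$ may depend on $j$. Put $\eta_j=|\zeta-\zeta'|$. Let $\Lambda_j$ be the maximum over $0<|x|\le1$ of $|x|^{-\gamma}$ times the difference to be estimated, and let it be attained where $|x|=\rho_j$. By \eqref{sup}, applied to $u_j$ and a translate in $y$,
\begin{equation}\label{outer}
|u_j(x,y)-u_j(x,y')|\le C(\rho)\sqrt{T_j+\kappa_j}\qquad\text{for }\rho\le|x|\le2\text{ and large }j.
\end{equation}

In case (a) we first show that
\begin{equation}\label{align}
\eta_j^{1-\gamma}=o(\Lambda_j),\qquad\eta_j=o(\rho_j).
\end{equation}
We may assume that $\eta_j>0$ and $(\zeta-\zeta')/\eta_j\to e$. By \eqref{neck} at scale $\eta_j$,
$$\liminf\Lambda_j\eta_j^{\gamma-1}\ge\sup_x|x|^{-\gamma}|b(x+e)-b(x)|.$$
The right side is infinite, since $\gamma<0$ and $b(tx+e)-b(tx)\to e\cdot\nabla b(x)\not\equiv0$ as $t\to\infty$. This proves the first assertion. The second follows from it, because the Lipschitz bound gives $\Lambda_j\le C\rho_j^{-\gamma}(\rho_j+\eta_j)$.

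We claim that $\Lambda_j\le C\mathcal M$ in case (a), and $\Lambda_j\le C(\mathcal M+\eta_j)$ in case (b). Suppose that the ratio tends to infinity along some sequence. Then $\rho_j\to0$ by \eqref{outer}. Let $v_j$ be the rescaling of $u_j$ by $\rho_j$ about $(\zeta,y)$. Let $v_j'$ be its rescaling about $(\zeta,y')$ in case (a), and about $(\zeta',y')$ in case (b). Both converge to $U$, by \eqref{neck} and \eqref{align}.

Put $\delta_j=\Lambda_j\rho_j^{\gamma-1}$. By the definition of $\mathcal M$, we have $\kappa_j=o(\delta_j^2)$, and $\nabla_yv_j$, $\nabla_yv_j'$ are $o(\delta_j)$ in $L^2_{loc}(\R^n)$. As in \eqref{outer}, $w_j:=(v_j-v_j')/\delta_j$ satisfies $w_j(x,y)-w_j(x,0)\to0$ locally uniformly in $\{x\ne0\}$. Also $|w_j(x,0)|\le|x|^\gamma$ for $|x|\le1/\rho_j$, with equality at a point of the unit sphere. By Lemma \ref{lin}, a subsequence converges to a Jacobi field $w(x)$ with $|w|\le|x|^\gamma$, and $w\ne0$ by \eqref{sup}. This contradicts \eqref{liou} and proves the claim. Part (a) follows.

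For (b) it remains to bound $\eta_j$. Fix a small $\rho$. By (D) and the homogeneity of $b$, for large $j$ there is $x$ with $|x|=\rho$ and $|u_j(\zeta+x,y')-u_j(\zeta'+x,y')|\ge c\eta_j$, where $c$ does not depend on $\rho$. The claim and \eqref{outer} give $c\eta_j\le C\rho^\gamma(\mathcal M+\eta_j)+C(\rho)\mathcal M$. We conclude by choosing $\rho$ small.
\end{proof}

Let $N_s(S)$ denote the $s$-neighborhood of a set $S$. For $0\le\mu<d$, we say that $E$ has property $(H_\mu)$ if there is $C$ such that
$$\int_{N_{\rho r}(E\cap B_r(z'))}|\nabla_Vu|^2\le C\rho^\mu\Big(\int_{B_{2r}(z')}|\nabla_Vu|^2+r^{n+\beta}\Big)$$
for all $z'\in E$, $r\le1/C$, $\rho\le1$ and all $m$-dimensional $V$. Property $(H_0)$ always holds. Bounding the supremum in $\mathcal M_j$ by a dyadic sum and using Fubini's theorem, we see that
\begin{equation}\label{max}
(H_\mu)\ \text{ and }\ d+2\gamma<\mu+2\qquad\text{imply}\qquad\int_{Y_j}\mathcal M_j^2\,dy\le C(T_j+\kappa_j).
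\end{equation}

\subsection{Non-concentration}
Let $\mathcal C_s:=\{|x|<s,\ |y|<s\}$. If $z$ is a density point of $E$ in $M$, then the measure of $\{|y|<4\}\setminus Y_j$ tends to zero. We must still control $\nabla_yu_j$ on the slices that miss $E$.

\begin{prop}\label{nc}
Let $z$ be a density point of $E$, and assume that $\kappa_j=o(T_j)$. Then a subsequence of $h_j:=\nabla_yu_j/\sqrt{T_j}$ converges strongly in $L^2(\mathcal C_1)$. The components of the limit $h$ are Jacobi fields in $\mathcal C_1\setminus\{x=0\}$.
\end{prop}

\begin{proof}
Fix a small $\eps>0$ and a dyadic $\delta\le\eps/8$, and put $Z_s:=\{|x|<\delta,\ |y|<s\}$. We drop the index $j$ and write $\mathrm{Err}$ for any quantity bounded by $(C\eps+C_\eps\delta^{1/2}+o(1))T$, where $C$ is independent of $\eps$ and $\delta$, and $C_\eps$ is independent of $\delta$. By Lemma \ref{lin} it suffices to prove
\begin{equation}\label{goal}
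\int_{Z_1}|\nabla_yu|^2\le\mathrm{Err}.
\end{equation}

\emph{Step 1: good slices.} Fix $\gamma\notin\Gamma$ with $3/2<d+2\gamma<2$. Let $\tau$ be a random vector in $\R^m$ with a smooth even density supported in $\{|\tau|<\eps\}$. Call $y\in Y_j$ \emph{good} if $\mathcal M_j(y)\le C_\eps\sqrt T$. By \eqref{max} with $\mu=0$, we can choose $C_\eps$ so that, for large $j$ and all $|y|<2$, the point $y-\tau$ is good with probability at least $1-\eps/4$.

Fix a good $y_0$. After a translation in $x$ that tends to zero, we have $\zeta(y_0)=0$. By Lemma \ref{slices}(a), there is $K=K(\eps)$ such that
\begin{equation}\label{trap}
|u(x,y)-u(x,y_0)|\le\ell(|x|):=K\sqrt T\,|x|^\gamma\qquad\text{for all good }y.
\end{equation}
Let $\rho_*:=T^{1/(d+1)}$. The choice of $\gamma$ gives $2(1-\gamma)<d+1<2(d+\gamma)$. Hence $\zeta(y)=o(\rho_*)$ for good $y$, and
\begin{equation}\label{ell}
\ell(\rho_*)=o(\rho_*),\qquad\int_{|x|<2\rho_*}\ell(|x|)\,dx=o(T),\qquad\ell(\rho)^2\rho^{d-1}\le K^2T\rho^{1/2}.
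\end{equation}

\emph{Step 2: random competitors.} Let $\phi\in C_c^\infty(\mathcal C_4)$ be a product of cutoffs in $x$ and in $y$, equal to $1$ on $\mathcal C_3$, and let $\Phi(X)=X+\phi(X)(0,\tau)$. Independently of $\tau$ we choose a map $\Psi$ as follows. For each dyadic $\rho\in[\rho_*,\delta]$, with probability $\rho$ we take
$$\Psi(X)=X+\phi(x/\rho,y)\,(\xi,0),\qquad\xi\text{ uniformly distributed in }\{|\xi|<A\ell(\rho)\},$$
where $A$ is a large constant depending only on $b$. With the remaining probability, which is at least $1-2\delta$, we take $\Psi$ to be the identity.

The random functions $\tilde u:=u\circ\Phi^{-1}\circ\Psi^{-1}$ are uniformly Lipschitz and equal $u$ outside $B_8$. We apply \eqref{var} twice. The linear terms have zero expectation, so in $B_{10}$
\begin{equation}\label{cost}
\mathbb E\,J(\tilde u)-J(u)\le C\eps^2T+C\sum_\rho\rho\,\ell(\rho)^2\rho^{d-2}\le(C\eps^2+C_\eps\delta^{1/2})T.
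\end{equation}
Since $\Phi(Z_1)\subset Z_2$, \eqref{grad} and \eqref{ell} also give
\begin{equation}\label{out}
\mathbb E\int_{B_{10}}|\nabla_y\tilde u|^2\le T+\mathrm{Err},\qquad\mathbb E\int_{B_8\setminus Z_2}|\nabla_y\tilde u|^2\le\int_{B_8\setminus Z_1}|\nabla_yu|^2+\mathrm{Err}.
\end{equation}

\emph{Step 3: quantiles.} For $0<t<1$ define
$$q_t(X):=\inf\{s:\ \mathbb P(\tilde u(X)\le s)\ge t\}.$$
These functions are uniformly Lipschitz and equal $u$ outside $B_8$. For each $X$, the function $t\mapsto q_t(X)$ is the increasing rearrangement of $\tilde u(X)$. Rearrangement preserves distributions and does not increase $L^2$ distances. Hence, for every direction $e$ and almost every $X$,
$$\int_0^1\chi_{\{q_t>0\}}\,dt=\mathbb P(\tilde u>0),\qquad\int_0^1|\p_eq_t|^2\,dt\le\mathbb E\,|\p_e\tilde u|^2.$$
As $u$ is an $o(T)$-minimizer in $B_{10}$, \eqref{cost} shows that $q_t$ is a $\sigma_t$-minimizer there, with $\int_0^1\sigma_t\,dt\le\eps\,\mathrm{Err}$. We apply Lemma \ref{poh} to $u$ and $q_t$ with $s=\eps$, and integrate over $\eps<t<1-\eps$. The result is
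$$\int_{B_8}|\nabla_yu|^2\le\int_\eps^{1-\eps}\!\!\int_{B_8}|\nabla_yq_t|^2\,dX\,dt+\mathrm{Err}.$$
In view of \eqref{out}, this implies
\begin{equation}\label{reduce}
\int_{Z_1}|\nabla_yu|^2\le\int_{Z_2}\int_\eps^{1-\eps}|\nabla_yq_t|^2\,dt\,dX+\mathrm{Err}.
\end{equation}

\emph{Step 4: the middle quantiles.} In $Z_2$ we have $\tilde u(x,y)=u(x',y-\tau)$, where $x'$ depends only on $x$ and $\Psi$. The laws of $\tilde u(x,y)$ and $\tilde u(x,y')$ therefore differ by at most $s:=C_\eps|y-y'|$ in total variation. Thus $q_{t-s}(x,y)\le q_t(x,y')\le q_{t+s}(x,y)$, and
\begin{equation}\label{yt}
|\nabla_yq_t|\le C_\eps\,\p_tq_t\qquad\text{almost everywhere.}
\end{equation}
By \eqref{trap}, $|\tilde u(X)-u(x,y_0)|\le\ell(|x|)$ with probability at least $1-\eps/2$. So $q_\eps(X)$ and $q_{1-\eps}(X)$ lie within $\ell(|x|)$ of $u(x,y_0)$, and
\begin{equation}\label{L1}
\int_\eps^{1-\eps}|\nabla_yq_t|\,dt\le C_\eps\,\ell(|x|).
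\end{equation}
By \eqref{ell} and the Lipschitz bound, the region $|x|<2\rho_*$ contributes $o(T)$ to \eqref{reduce}.

Now let $\rho/2<|x|\le\rho$, with $\rho\in[\rho_*,\delta]$ dyadic. We claim that
\begin{equation}\label{Linf}
\p_tq_t(X)\le C_\eps\,\ell(\rho)/\rho\qquad\text{for }\eps<t<1-\eps.
\end{equation}
We may assume that $q_{1-\eps}(X)>0$, so that $\mathbb P(\tilde u(X)>0)\ge\eps$. Then, with probability at least $\eps/2$, the point $y-\tau$ is good and $u(x,y-\tau)>0$.

Fix such a $\tau$, and consider $f(\xi):=u(x-\xi,y-\tau)$ for $|\xi|<A\ell(\rho)=o(\rho)$. By \eqref{neck} and (D), $f$ is the positive part of a $C^1$ function whose gradient is within $o(1)$ of a constant vector of length at least $c$. The interval $I:=(q_\eps(X),q_{1-\eps}(X))$ lies within $C\ell(\rho)$ of $f(0)$. So, if $A$ is large, $f$ takes all the values in $I$ on each chord that is parallel to this vector and meets $\{|\xi|<\ell(\rho)\}$. Since $f$ is Lipschitz, the law of $f(\xi)$ dominates $c/\ell(\rho)$ times Lebesgue measure on $I$. The scale $\rho$ is chosen with probability $\rho$, so the law of $\tilde u(X)$ dominates $c\eps\rho/\ell(\rho)$ times Lebesgue measure on $I$. This proves \eqref{Linf}.

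By \eqref{yt}, \eqref{L1} and \eqref{Linf}, this shell contributes at most $C_\eps\ell(\rho)^2\rho^{d-1}$ to \eqref{reduce}. Summing over $\rho$ with \eqref{ell}, we obtain \eqref{goal}.
\end{proof}

\section{Partial regularity of the singular set}

\subsection{Regularity of the limit}
We keep the notation of Section 4.

\begin{lem}\label{limit}
Assume that $E$ has property $(H_\mu)$ with $0<\mu<d$, and let $h$ be as in Proposition \ref{nc}. If $\mu'<\mu+2$, then for all $\theta\le1/2$
\begin{align}
\int_{B_{1/2}\cap\{|x|<\theta\}}|h|^2&\le C\theta^{\mu'}&&\text{when }\mu'<d,\label{tube}\\
\min_{A\in\R^{m\times d}}\int_{B_\theta}|h-A\nabla b|^2&\le C\theta^{m+\mu'}&&\text{when }\mu'>d.\label{ball}
\end{align}
\end{lem}

\begin{proof}
Subtract from $u_j(x,y)$ its mean over $|y|<1$ and divide by $\sqrt{T_j}$. By the Poincar\'e inequality, these functions converge strongly in $L^2(\mathcal C_1)$ to a function $P$ with $\nabla_yP=h$. We write $\|\cdot\|_\theta$ for the norm of $L^2(\{|x|<\theta\})$, and $P(y)$ for $P(\cdot,y)$.

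Choose $\gamma\notin\Gamma$ with $2<d+2\gamma<\min\{d,\mu+2\}$. We square the estimate of Lemma \ref{slices}(a), integrate in $x,y,y'$, and use \eqref{max}. The convergence is strong and $Y_j$ has asymptotically full measure, so
\begin{equation}\label{P}
\int_{|y|<1}\|P(y)\|_\theta^2\,dy\le C\theta^{d+2\gamma}.
\end{equation}

Any finite difference $w$ of $P$ in $y$, of order at least one, is a Jacobi field. For a cutoff $\phi$ supported away from the axis, \eqref{stable} on each slice and an integration by parts give
$$\int|\nabla_y(w\phi)|^2\le\int_{\{U>0\}}|\nabla(w\phi)|^2+\int_{F(U)}U_{\nu\nu}w^2\phi^2=\int w^2|\nabla\phi|^2.$$
By \eqref{P}, $\int_{|x|<\theta}w^2=o(\theta^2)$, so the resulting inequality holds also when $\phi$ does not vanish near the axis. By induction on $k$, we get $\|\nabla_y^kP\|_{L^2(\mathcal C_{1/2})}\le C_k$ for all $k$. Interpolation in $y$ with \eqref{P} yields $\sup_{|y|<1/2}\|h(y)\|^2_\theta\le C\theta^{\mu'}$ for every $\mu'<d+2\gamma$. This proves \eqref{tube}.

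If $\mu'>d$, choose instead $\gamma\notin\Gamma$ with $\mu'<d+2\gamma<\mu+2$, so that $0<\gamma<1$. Let $\Pi_\theta$ be the orthogonal projection of $L^2(\{|x|<\theta\})$ onto $\{a\cdot\nabla b:a\in\R^d\}$. By (D) and the Lipschitz bound,
$$\|u_j(\cdot+\zeta'-\zeta,y')-u_j(\cdot,y')-(\zeta'-\zeta)\cdot\nabla b\|_\theta=o(1)\,|\zeta'-\zeta|$$
uniformly for $y,y'\in Y_j$. Hence Lemma \ref{slices}(b) gives \eqref{P} for the new $\gamma$, with $P-\Pi_\theta P$ in place of $P$. By interpolation,
$$\|(1-\Pi_\theta)\nabla_y^kP(y)\|_\theta^2\le C\theta^{\mu'}\qquad\text{for }|y|<1/2,\ k=1,2.$$
Write $\Pi_\theta\nabla_y^2P(y)=a_\theta(y)\nabla b$. Then $|a_\theta-a_{\theta/2}|^2\le C\theta^{\mu'-d}$, so $a_\theta$ is bounded, and $\|\nabla_yh(y)\|_\theta^2\le C\theta^d$. With $A\nabla b:=\Pi_\theta h(0)$ we obtain $\|h(y)-A\nabla b\|_\theta^2\le C(\theta^{\mu'}+\theta^{d+2})$ for $|y|<\theta$. This proves \eqref{ball}.
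\end{proof}

\subsection{Proof of Theorem \ref{main}}
For $z$ in an admissible set $E$, let
$$T(z,r,V):=r^{-n}\int_{B_r(z)}|\nabla_Vu|^2,\qquad T(z,r):=\min_{\dim V=m}T(z,r,V),$$
and let $V(z,r)$ attain the minimum. By (A), $V(z,r)\to V_z$. Moreover, for small $r$ the quadratic form $e\mapsto r^{-n}\int_{B_r(z)}u_e^2$ has $d$ eigenvalues bounded below, uniformly on $E$. Hence, for every $V$,
\begin{equation}\label{tilt}
|V-V(z,r)|^2\le C\,T(z,r,V).
\end{equation}
Below, a \emph{decomposition} of a set is a covering of $\mathcal H^m$-almost all of it by countably many admissible subsets. By Section 3, $\Sigma(u)$ has a decomposition.

\smallskip
\emph{Step 1: a criterion for $(H_\mu)$.} Let $c_0(n)$ be small, $\theta\le1/80$ and $0<\mu<d$. Let $E'$ be the compact set of points $z\in E$ such that, for all $r\le1/K$ and all $V$,
\begin{equation}\label{step}
\int_{B_{r/40}(z)\cap N_{\theta r}(E)}|\nabla_Vu|^2\le c_0\theta^\mu\int_{B_r(z)}|\nabla_Vu|^2+Kr^{n+\beta}.
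\end{equation}
We claim that $E'$ has property $(H_\mu)$. Let $S=E'\cap B_r(z)$, and for $s\le r$ let $I(s)=\int_{N_s(S)}|\nabla_Vu|^2$. Take a maximal $s/80$-separated set $\{z_i\}$ in $S$. It has at most $C(r/s)^m$ points, the balls $B_{s/40}(z_i)$ cover $N_{\theta s}(S)$, and the balls $B_s(z_i)$ overlap at most $1/c_0$ times. Summing \eqref{step} we get $I(\theta s)\le\theta^\mu I(s)+Cr^ms^{d+\beta}$, and the claim follows by iteration.

\smallskip
\emph{Step 2: improvement of $\mu$.} Let $z$ be a density point of $E$. For every $\eps>0$ there are $\theta,K$ such that, for $r\le1/K$ and $V=V(z,r)$,
\begin{equation}\label{step0}
r^{-n}\int_{B_{r/40}(z)\cap N_{\theta r}(E)}|\nabla_Vu|^2\le\eps\,T(z,r)+Kr^\beta.
\end{equation}
Otherwise this fails for $\theta=1/j$, $K=j$ and some $r_j\le1/j$. Then $r_j^\beta=o(T(z,r_j))$, and we contradict Proposition \ref{nc}.

By \eqref{tilt} and the Lipschitz bound, \eqref{step0} extends to all $V$, with $C(\eps+\theta^d)T(z,r,V)+2Kr^\beta$ on the right. Taking $\eps$ and $\theta$ small, and then $\mu>0$ small, we obtain \eqref{step}. The parameters may be taken rational. So, by Step 1, $E$ has a decomposition into sets each of which has property $(H_\mu)$ for some $\mu>0$.

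Suppose now that $E$ has property $(H_\mu)$ with $\mu>0$, and let $0<\mu''<\mu'<\min\{d,\mu+2\}$. By \eqref{tube}, the same argument gives \eqref{step0} for each small fixed $\theta$, with $\eps=C\theta^{\mu'}$ and $K=K(\theta)$. For small $\theta$ we obtain \eqref{step} with exponent $\mu''$. So $E$ has a decomposition into sets with property $(H_{\mu''})$.

We repeat this finitely many times on each piece. The result is a decomposition of $\Sigma(u)$ into sets with property $(H_\mu)$, where $\mu+2>d+\beta$. Here we use that $\beta<2$.

\smallskip
\emph{Step 3: decay.} Let $E$ be one of these sets and $z$ a density point, and fix $\beta<\beta'<\mu'-d<\mu+2-d$. We claim that there are $\theta,K$ such that
\begin{equation}\label{improve}
T(z,\theta r)\le\theta^{\beta'}T(z,r)+Kr^\beta\qquad\text{for }r\le1/K.
\end{equation}
If this fails for a given small $\theta$ and every $K$, we find $r_j\to0$ with $r_j^\beta=o(T(z,r_j))$ and $T(z,\theta r_j)>\theta^{\beta'}T(z,r_j)$. We take $V_j=V(z,r_j)$, and let $A$ attain the minimum in \eqref{ball} on $B_{20\theta}$. For $e\in\R^m$, the derivative of $u_j$ in the direction $(-\sqrt{T_j}\,A^Te,e)$ equals $\sqrt{T_j}\,e\cdot(h_j-A\nabla_xu_j)$. These directions form an $m$-dimensional subspace. The strong convergence of $h_j$ and $\nabla u_j$ therefore gives
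$$T(z,\theta r_j)\le(C\theta^{\mu'-d}+o(1))\,T(z,r_j).$$
This is a contradiction if $\theta$ is small, and \eqref{improve} is proved.

By iteration, $T(z,r)\le C(z)r^\beta$. Applying \eqref{tilt} at consecutive dyadic scales, we get $|V(z,r)-V_z|\le C(z)r^{\beta/2}$, and \eqref{decay} follows.

\smallskip
\emph{Step 4: conclusion.} After a further decomposition, \eqref{decay} holds uniformly on $E$. Let $z,z'\in E$ be close. By \eqref{tilt} in $B_{|z-z'|}(z)$,
$$|V_z-V_{z'}|\le C|z-z'|^{\beta/2}.$$
Next let $z_j\to z$ in $E$. We apply Lemma \ref{slices}(b) with $r_j=20|z_j-z|$, $V_j=V_z$ and any $\gamma\in(0,1)\setminus\Gamma$. At the two points corresponding to $z$ and $z_j$ we have $\mathcal M_j\le Cr_j^{\beta/2}$. Hence
$$\dist(z'-z,V_z)\le C(z)\,|z'-z|^{1+\beta/2}\qquad\text{for all }z'\in E.$$
One more decomposition makes $C(z)$ uniform, and makes each piece a graph over an $m$-plane. The last two inequalities are then the hypotheses of Whitney's extension theorem in $C^{1,\beta/2}$ \cite[Chapter VI]{St}. So each piece lies on a $C^{1,\beta/2}$ manifold. \qed

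\subsection{Proof of Theorem \ref{sharp}}
Put $\alpha=\beta/2$ and $\varrho=\dist(\cdot,M)$. We work in a small neighborhood of $0$. Whitney's theorem, applied to a $C^{0,\alpha}$ orthonormal frame of the normal bundle, gives a $C^{1,\alpha}$ map $\Phi$ into $\R^d$ with $\Phi=0$ and $D\Phi D\Phi^T=I$ on $M$. Away from $M$ this map is smooth, with $|D^k\Phi|\le C_k\varrho^{1+\alpha-k}$ for $k\ge2$, and $|\Phi|$ is comparable to $\varrho$.

Let $b$ be a non-flat minimizing cone in $\R^d$. Write $b=\bar b^+$, where $\bar b$ is one-homogeneous and smooth, with $\nabla\bar b\ne0$ away from $0$. We define
$$u:=\bar u^+,\qquad\bar u:=a\,\bar b(\Phi),\qquad a:=\frac{|\nabla\bar b(\Phi)|}{|D\Phi^T\nabla\bar b(\Phi)|}.$$
Then $|D^k(a-1)|\le C_k\varrho^{\alpha-k}$, $c\le|\nabla\bar u|\le C$, and $|\nabla\bar u|=1$ on $F(u)\setminus M$. The free boundary is smooth away from $M$, and the blow-up at $z\in M$ is $b(D\Phi(z)X)$.

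It remains to check almost minimality. Fix a large $K$. A ball $B_r(z)$ either falls under Case 3 below, or is contained in a ball of comparable radius that falls under Case 1 or 2. We use the following consequence of stationarity. If $U$ is a Lipschitz global minimizer, and $\xi$ is supported in $B_{2r}(z)$ with $|D\xi|\le Cr^\alpha$, then $U(X+\xi(X))$ is a $Cr^{n+\beta}$-minimizer in $B_{2r}(z)$. Below, $\phi\in C_c^\infty(B_{2r}(z))$ is a standard cutoff equal to $1$ on $B_r(z)$.

\emph{Case 1: $z\in M$.} Let $Q=D\Phi(z)$, $U=b(Q(X-z))$ and $\xi=\phi\,Q^T(\Phi-Q(X-z))$. Put $v=U(X+\xi)$ and $f=\phi(a-1)$. Then
$$J((1+f)v)+J((1-f)v)=2J(v)+2\int|\nabla(fv)|^2\le2J(U)+Cr^{n+\beta}.$$
Since $J((1-f)v)\ge J(U)$, the function $(1+f)v$ is a $Cr^{n+\beta}$-minimizer. It equals $u$ in $B_r(z)$.

\emph{Case 2: $z\in F(u)$ and $r\le\varrho(z)/K$.} Choose a matrix $Q$ with orthonormal rows such that $|Q-D\Phi(z)|\le C\varrho(z)^\alpha$ and $Q^T\nabla\bar b(\Phi(z))=\nabla\bar u(z)$. Let $\bar U=\bar b(\Phi(z)+Q(X-z))$. Then $\bar u-\bar U$ vanishes to first order at $z$, and its Hessian is at most $C\varrho(z)^{\alpha-1}\le Cr^{\alpha-1}$ in $B_{2r}(z)$. By the implicit function theorem, $\bar U+\phi(\bar u-\bar U)=\bar U(X+\xi)$, with $\xi$ parallel to $\nabla\bar u(z)$ and $|D\xi|\le Cr^\alpha$. The observation above applies to $U=\bar U^+$.

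\emph{Case 3: $B_{Kr}(z)$ does not meet $F(u)$.} In $B_r(z)$, either $u=0$, or $u\ge cKr$ and $|\Delta u|\le Cr^{\alpha-1}$. In the second case let $w$ be the harmonic replacement of $u$. For a competitor $v$, the Poincar\'e inequality gives $\int|\nabla(v-w)|^2\ge cK^2|\{v\le0\}|$. So $w$ minimizes $J$ if $K$ is large, and $J(u)-J(w)=\int|\nabla(u-w)|^2\le Cr^{n+\beta}$.

This proves the first statement. For the second, let $M$ be the product of $\R^{m-1}$ with the graph of
$$f(t)=\sum_{k\ge1}\lambda^{-k(1+\alpha)}\sin(\lambda^kt),$$
where $\lambda$ is large. Then $f\in C^{1,\alpha}$. If $M$ met an $m$-dimensional $C^{1,\alpha'}$ manifold, $\alpha<\alpha'\le1$, in a set of positive measure, then by Fubini's theorem $f$ would agree with a $C^{1,\alpha'}$ function on a set of positive length. For each large $k$, that set contains three points $t$, $t\pm\pi\lambda^{-k}$ with $|\sin(\lambda^kt)|\ge1/2$. The $k$-th term dominates the second difference of $f$ at these points, which is thus at least $\lambda^{-k(1+\alpha)}$ in absolute value. For a $C^{1,\alpha'}$ function it is $O(\lambda^{-k(1+\alpha')})$, a contradiction. \qed

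\begin{thebibliography}{DEST}

\bibitem[AC]{AC} H. W. Alt, L. A. Caffarelli, \emph{Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. 325 (1981).

\bibitem[CJK]{CJK} L. A. Caffarelli, D. Jerison, C. E. Kenig, \emph{Global energy minimizers for free boundary problems and full regularity in three dimensions}, Contemp. Math. 350 (2004).

\bibitem[CV]{CV} M. Carducci, B. Velichkov, \emph{Uniqueness of one-phase cones with isolated singularity}, arXiv:2609.35175.

\bibitem[CN]{CN} J. Cheeger, A. Naber, \emph{Quantitative stratification and the regularity of harmonic maps and minimal currents}, Comm. Pure Appl. Math. 66 (2013).

\bibitem[DEST]{DEST} G. David, M. Engelstein, M. Smit Vega Garcia, T. Toro, \emph{Regularity for almost-minimizers of variable coefficient Bernoulli-type functionals}, Math. Z. 299 (2021).

\bibitem[DaET]{DaET} G. David, M. Engelstein, T. Toro, \emph{Free boundary regularity for almost-minimizers}, Adv. Math. 350 (2019).

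\bibitem[DaT]{DaT} G. David, T. Toro, \emph{Regularity of almost minimizers with free boundary}, Calc. Var. Partial Differential Equations 54 (2015).

\bibitem[DJ]{DJ} D. De Silva, D. Jerison, \emph{A singular energy minimizing free boundary}, J. Reine Angew. Math. 635 (2009).

\bibitem[DS]{DS} D. De Silva, O. Savin, \emph{Almost minimizers of the one-phase free boundary problem}, arXiv:1901.02007.

\bibitem[EE]{EE} N. Edelen, M. Engelstein, \emph{Quantitative stratification for some free-boundary problems}, Trans. Amer. Math. Soc. 371 (2019).

\bibitem[ESV]{ESV} M. Engelstein, L. Spolaor, B. Velichkov, \emph{Uniqueness of the blow-up at isolated singularities for the Alt--Caffarelli functional}, Duke Math. J. 169 (2020).

\bibitem[FR]{FR} X. Fern\'andez-Real, \emph{Overview and recent progress on the classical Bernoulli free boundary problem}, arXiv:2611.26636.

\bibitem[JS]{JS} D. Jerison, O. Savin, \emph{Some remarks on stability of cones for the one-phase free boundary problem}, Geom. Funct. Anal. 25 (2015).

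\bibitem[KN]{KN} D. Kinderlehrer, L. Nirenberg, \emph{Regularity in free boundary problems}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 4 (1977).

\bibitem[M]{M} U. Menne, \emph{Second order rectifiability of integral varifolds of locally bounded first variation}, J. Geom. Anal. 23 (2013).

\bibitem[NV]{NV} A. Naber, D. Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. 185 (2017).

\bibitem[O]{O} OpenAI, \emph{The critical dimension for one-phase Bernoulli minimizers}, preprint (2026), github.com/openai/math.

\bibitem[S1]{S1} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).

\bibitem[S2]{S2} L. Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993).

\bibitem[S3]{S3} L. Simon, \emph{Rectifiability of the singular set of energy minimizing maps}, Calc. Var. Partial Differential Equations 3 (1995).

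\bibitem[St]{St} E. M. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.

\bibitem[V]{V} B. Velichkov, \emph{Regularity of the one-phase free boundaries}, Springer, 2023.

\bibitem[W]{W} G. S. Weiss, \emph{Partial regularity for a minimum problem with free boundary}, J. Geom. Anal. 9 (1999).

\end{thebibliography}

\end{document}
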